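\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{exmp}[theorem]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\lc}{lc}
\DeclareMathOperator{\TV}{TV}

\begin{document}
\title{Brascamp--Lieb inequalities for arbitrary subgroups of a Lie group}
\author{Claude}
\date{Autonomous unpublished manuscript}

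\begin{abstract}
We determine, up to the boundary, the Lebesgue exponents for which a local Brascamp--Lieb inequality holds for the quotient maps $G\to G/H_j$, where $G$ is any real Lie group and the $H_j$ are any closed subgroups. The exponents form a rational polytope, cut out by dimension conditions on filtrations of the Lie algebra.
\end{abstract}

\maketitle

\section{Introduction}

Building on the Loomis--Whitney inequality of F\"assler--Pinamonti \cite{FP}, Huang and Stovall \cite{HS} studied analogues of the Brascamp--Lieb inequalities for vertical projections on the Heisenberg group. Their necessary conditions and sufficient conditions do not agree in general. They asked for sharp conditions, and also proposed considering more general projections, more general nilpotent groups, and forms with a cutoff. In this article we solve the problem with a cutoff, up to the boundary of the set of exponents, for every Lie group and every finite family of closed subgroups.

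Let $G$ be a real Lie group of dimension $n$ with Lie algebra $\g$. Let $H_1,\dots,H_m$ be closed subgroups with Lie algebras $\h_j$ of codimension $n_j\geq1$, and let $\pi_j(g):=gH_j$. The $H_j$ need not be normal. We equip $G$ and the $G/H_j$ with measures having smooth positive densities, and for compact $K\subseteq G$ we set
\[
\cM_K(f_1,\dots,f_m):=\int_K\prod_{j=1}^m f_j\circ\pi_j(g)\,dg .
\]
We ask for which $p_1,\dots,p_m\in[1,\infty]$ the inequality
\begin{equation}\label{E:main}
\cM_K(f_1,\dots,f_m)\lesssim\prod_{j=1}^m\|f_j\|_{L^{p_j}(G/H_j)}
\end{equation}
holds for every $K$, uniformly over nonnegative continuous $f_j$. By left translation, it is enough to consider one neighborhood $K$ of the identity. For $m=2$, this is the local $L^p$-improving problem for the Radon transform of a homogeneous double fibration.

A \emph{filtration} of $\g$ is a sequence $F$ of subspaces $F_0\leq F_1\leq\cdots$ such that $F_k=\g$ for large $k$ and
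\[
[F_k,F_l]\subseteq F_{k+l},\qquad k,l\geq0.
\]
Taking codimensions in $\g$, we define
\[
Q(F):=\sum_{k\geq0}\codim F_k,\qquad Q_j(F):=\sum_{k\geq0}\codim(F_k+\h_j).
\]
Each filtration gives a family of Carnot--Carath\'eodory balls, and hence a necessary condition.

\begin{theorem}\label{T:nec}
If \eqref{E:main} holds, then
\begin{equation}\tag{F}\label{F}
\sum_{j=1}^m\frac{Q_j(F)}{p_j}\leq Q(F)\qquad\text{for every filtration $F$ of $\g$.}
\end{equation}
\end{theorem}

Our main result says that, away from the boundary, there is no other obstruction.

\begin{theorem}\label{T:main}
If $p_1,\dots,p_m$ obey \eqref{F}, then for every $\eps>0$, inequality \eqref{E:main} holds with the exponents $(1+\eps)p_1,\dots,(1+\eps)p_m$.
\end{theorem}

Let $\cP$ be the set of $(p_1^{-1},\dots,p_m^{-1})\in[0,1]^m$ obeying \eqref{F}. Thus \eqref{E:main} holds in the interior of $\cP$ and fails outside $\cP$. Finding $\cP$ is a finite algebraic problem.

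\begin{theorem}\label{T:polytope}
The set $\cP$ is a polytope with rational vertices, and it suffices to check \eqref{F} for filtrations with $F_{2^n}=\g$. If $\g$ and the $\h_j$ are given by real algebraic numbers, then $\cP$ can be computed by a finite algorithm.
\end{theorem}

We do not decide whether \eqref{E:main} holds on the whole boundary of $\cP$. In particular, Theorem~\ref{T:main} gives dilation-invariant inequalities, such as those in \cite{HS}, only with an arbitrarily small loss; see Example~\ref{Ex:Heis}.

\subsection*{Prior results}
For $G=\R^n$, the global and local inequalities were characterized by Bennett--Carbery--Christ--Tao \cite{BCCT1,BCCT2}. For homomorphisms, that is, for normal $H_j$, the theory has been extended to locally compact abelian groups \cite{BC} and to compact and homogeneous Lie groups \cite{CLL}. Normality is a severe restriction: on the Heisenberg group it leaves only H\"older's inequality \cite{CLL}. On some compact homogeneous spaces, heat flow gives sufficient conditions \cite{CarlenLiebLoss,BCELM}.

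For non-normal subgroups, $\cM_K$ is a multilinear Radon-like transform with curvature. When all fibers are one-dimensional, the exponents are known up to the boundary for arbitrary smooth submersions, by Tao--Wright \cite{TW} and Stovall \cite{Stovall}, following Christ \cite{Christ}; see \cite{CDSS} for endpoints. For fibers of higher dimension, the general results concern particular scaling relations or nondegeneracy hypotheses. These include the nonlinear Brascamp--Lieb inequality \cite{BBBCF}, which requires $\sum n_j/p_j=n$, and the work of Gressman \cite{G1,G2}. Nilpotent groups have been proposed as the model case for the remaining problem; see \cite[\S2]{Huang}. There, Huang \cite{Huang} has obtained sharp global bounds for coordinate vertical projections on the Heisenberg group, and Mao--Zhang \cite{MZ} have proved Loomis--Whitney inequalities on a class of groups of step two. Theorem~\ref{T:main} makes no assumption on the group, on the dimensions of the fibers, or on how the fibers meet.

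\subsection*{Outline}
Section~\ref{S:ex} contains examples, and Section~\ref{S:nec} proves Theorems~\ref{T:nec} and~\ref{T:polytope}. The proof of Theorem~\ref{T:main} has two parts.

In Section~\ref{S:def} we treat subanalytic sets. The main point is that any analytic family of boxes in $G$, however curved, is dominated by a filtration. We obtain the filtration from leading coefficients of polynomial tangent vectors in a space of jets. The argument is modeled on the theorem of Magnani--Vittone \cite{MV} that a submanifold of a stratified group blows up to a subgroup at points of maximal degree. The use of jets to measure orders of vanishing is familiar from \cite{Mustata}.

In Section~\ref{S:gen} we pass to arbitrary functions, using the entropy formulation of \cite{CCE}. We localize a random point to a decreasing sequence of subanalytic sets. Each is chosen by a minimization akin to the choice of widths in \cite{TW}. Different stages are compared using conditionally independent copies, as in \cite{ZY}.

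\subsection*{Notation}
We write $A\lesssim B$ for $A\leq CB$. Constants may depend on $G$, the $H_j$, the measures, $K$, the exponents, $\eps$, and any fixed definable family under discussion. We put $c_j:=1/p_j$ and write $L_j:\g\to\g/\h_j$ for the quotient map. Lebesgue measure in the relevant dimension is $|\cdot|$; in dimension zero this is counting measure.

\section{Examples}\label{S:ex}

For $V\leq\g$, let
\[
\psi(V):=\codim V-\sum_j c_j\codim(V+\h_j),
\]
so that \eqref{F} reads $\sum_k\psi(F_k)\geq0$. Suppose that $\delta_r$, $r>0$, is a diagonalizable one-parameter group of automorphisms preserving each $\h_j$. Then the Grassmannian limits $\lim_{r\to0}\delta_rF_k$ form a $\delta_r$-invariant filtration with the same $Q$ and no smaller $Q_j$. In that case only invariant filtrations need to be checked.

\begin{exmp}
If $\g$ is abelian, then \eqref{F} says that $\psi(V)\geq0$ for all $V$, which is the local criterion of \cite{BCCT2}. In general, a subalgebra $V$ gives the filtration $(V,\g,\dots)$ and the condition $\psi(V)\geq0$. An arbitrary subspace gives the filtration $(0,V,\g,\dots)$ and the condition $\psi(0)+\psi(V)\geq0$. Thus curvature has no effect on the hyperplane $\psi(0)=0$ considered in \cite{BBBCF}.

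Subalgebras alone do not determine $\cP$. For three distinct horizontal lines in the three-dimensional Heisenberg algebra and $c_1=c_2=c_3=c$, they require only $c\leq\frac12$. Taking $V$ to be the horizontal plane gives $c\leq\frac49$.
\end{exmp}

\begin{exmp}\label{Ex:Heis}
For the vertical projections of \cite{HS}, $\g=\R^d\oplus\R^d\oplus\R$ is the Heisenberg algebra, and each $\h_j$ lies in one of the first two summands. Using the automorphisms $(x,y,t)\mapsto(rx,r^2y,r^3t)$, we may assume that $F_k=A_k\oplus B_k\oplus C_k$. On such subspaces $\psi$ splits as
\[
\psi(A\oplus B\oplus C)=\alpha(A)+\beta(B)+\zeta(C),\qquad \alpha(\R^d)=\beta(\R^d)=\zeta(\R)=0 .
\]
If $N$ is the first index with $C_N=\R$, then $A_k\perp B_{N-1-k}$ for $k<N$. Grouping the terms of $\sum_k\psi(F_k)$ in this way, we see that \eqref{F} is equivalent to
\[
\alpha(V)\geq0,\qquad \beta(V)\geq0,\qquad \alpha(V)+\beta(W)+\zeta(0)\geq0
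\]
for all $V\leq\R^d$ and $W\leq V^\perp$. The scaling condition (A) of \cite{HS} is $\alpha(0)=\beta(0)=-\zeta(0)$. Under it, the displayed conditions are exactly their necessary conditions (B1), (B2), (C1), and (C2).

By Theorem~\ref{T:main} and rescaling, these necessary conditions imply \eqref{E:main} on the homogeneous ball of radius $R\geq1$, with exponents $(1+\eps)p_j$ and constant $O(R^{(2d+2)\eps})$. The additional hypothesis (C) of \cite{HS} is not needed for this.
\end{exmp}

\begin{exmp}
We finish with an example of arbitrary step and fiber dimension. Let $k\geq2$, let $\Gamma(s):=(s^\alpha)_{1\leq|\alpha|\leq k}\in\R^N$ for $s\in\R^d$, and let $M:=\sum_{1\leq|\alpha|\leq k}|\alpha|$. Consider
\[
Tf(x):=\int_{[0,1]^d}f(x+\Gamma(s))\,ds .
\]
The fibers of $(x,s)\mapsto x$ and $(x,s)\mapsto x+\Gamma(s)$ are tangent, respectively, to $X_i:=\partial_{s_i}$ and $Y_i:=\partial_{s_i}-\partial_i\Gamma\cdot\nabla_x$. Together with $Z_\alpha:=\partial^\alpha\Gamma\cdot\nabla_x$, $2\leq|\alpha|\leq k$, these form a frame spanning a nilpotent Lie algebra, with
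\[
[Y_l,X_i]=Z_{e_i+e_l},\qquad [X_i,Z_\alpha]=[Y_i,Z_\alpha]=Z_{\alpha+e_i}.
\]
So our theorems apply, with $\h_1$ spanned by the $X_i$ and $\h_2$ by the $Y_i$.

Call the first index $l$ with $v\in F_l$ the weight of $v$. Let $\xi_i,\eta_i$ be the weights of $X_i,Y_i$, with averages $\xi,\eta$. Dilating the $s_i$ at distinct rates, we may assume that each $F_l\cap\h_j$ is a coordinate subspace. Then $Q-Q_1=d\xi$ and $Q-Q_2=d\eta$, and \eqref{F} reads
\[
(c_1+c_2-1)Q\leq d(c_1\xi+c_2\eta).
\]
Now $Q$ is at most the sum of the weights of any basis. If $\alpha_l>0$, then $Z_\alpha$ has weight at most $\sum_i\alpha_i\xi_i-\xi_l+\eta_l$. Averaging over $l$ with probabilities $\alpha_l/|\alpha|$ and summing in $\alpha$ gives
\[
Q\leq(M-N+d)\xi+N\eta .
\]
Equality is attained when $\xi_i=\xi\leq\eta=\eta_i$ for all $i$, and the same holds with $\xi$ and $\eta$ exchanged. So only $(\xi,\eta)=(0,1),(1,0),(1,1)$ matter. Consequently, for $1<p\leq q<\infty$, $T$ maps $L^p$ to $L^q$ if
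\[
\frac1p-\frac1q<\min\Big(\frac d{Np},\frac d{Nq'},\frac dM\Big),
\]
and it does not if the reverse strict inequality holds. For $d=1$ this is the trapezoid of \cite{Christ}.
\end{exmp}

\section{Necessity}\label{S:nec}

A basis $e_1,\dots,e_n$ of $\g$ with integer weights $w_i\geq0$ is \emph{adapted} to $F$ if each $F_k$ is spanned by the $e_i$ with $w_i\leq k$. Then $Q(F)=\sum_i w_i$. If $[e_i,e_l]=\sum_k b_{il}^ke_k$, the bracket condition on $F$ says that
\begin{equation}\label{E:weights}
w_k\leq w_i+w_l\qquad\text{whenever } b_{il}^k\neq0 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{T:nec}]
Take an adapted basis and set $\delta_re_i:=r^{w_i}e_i$ for $0<r\leq1$. For a small fixed $\sigma$, let $\Omega_r:=\{\exp(\delta_ru):|u|\leq\sigma\}$. Then $|\Omega_r|\sim r^{Q(F)}$. We claim that $|\pi_j\Omega_r|\lesssim r^{Q_j(F)}$.

A change of adapted basis amounts to changing $\sigma$ by a factor bounded uniformly in $r$. So for fixed $j$ we may assume that the basis contains a basis of $\h_j$. The remaining vectors span a complement $\mathfrak m$, and their weights sum to $Q_j(F)$.

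By \eqref{E:weights}, the brackets $\delta_r^{-1}[\delta_ru,\delta_rv]$ have uniformly bounded structure constants. Their Campbell--Hausdorff products $*_r$ are therefore defined on a fixed ball, with uniformly bounded derivatives. By the inverse function theorem, if $\sigma$ is small, every $u$ with $|u|\leq\sigma$ can be written as $u'*_ru''$, with $u'\in\mathfrak m$, $u''\in\h_j$, and $|u'|,|u''|\lesssim\sigma$. Hence $\pi_j\exp(\delta_ru)=\pi_j\exp(\delta_ru')$, which proves the claim.

Applying \eqref{E:main} to continuous approximations of the indicator functions of the $\pi_j\Omega_r$ gives $r^{Q(F)}\lesssim r^{\sum_jc_jQ_j(F)}$. Now let $r\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:polytope}]
The \emph{pattern} of an ordered basis consists of the set of $(i,l,k)$ with $b_{il}^k\neq0$, together with the sets
\[
I_j:=\{i: e_i\notin\h_j+\langle e_1,\dots,e_{i-1}\rangle\}.
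\]
There are finitely many patterns. Each determines a pointed cone, given by \eqref{E:weights} and $0\leq w_1\leq\dots\leq w_n$. An ordered basis and an integer point $w$ of its cone determine a filtration with
\[
Q(F)=\sum_iw_i,\qquad Q_j(F)=\sum_{i\in I_j}w_i,
\]
and every filtration arises in this way. These expressions are linear in $w$, so it suffices to check the finitely many extreme rays of the cones of the patterns that occur.

Each ray is cut out by $n-1$ independent equations whose coefficient vectors are integral and of length at most $\sqrt3$. By Cramer's rule and Hadamard's inequality, it has an integer generator with entries at most $3^{(n-1)/2}\leq2^n$. Finally, whether a pattern occurs is a first-order question about the real field, and so is decidable by Tarski's theorem.
\end{proof}

\section{Sufficiency for definable sets}\label{S:def}

From now on we fix $(c_j)\in\cP$. Deleting indices if necessary, we assume that all $c_j>0$. The following proposition is the only step of the sufficiency proof that uses the Lie bracket.

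\begin{prop}\label{P:jets}
Let $O\subseteq\R^n$ be open and nonempty, and let $\gamma(t,u)$ be a real analytic map from a neighborhood of $\{0\}\times O$ to $G$. Let
\[
\omega(t,u):=\gamma^{-1}\partial_u\gamma:\R^n\to\g
\]
be its left-trivialized differential in $u$. Suppose that for every $u\in O$, $\det\omega(\cdot,u)$ vanishes to order exactly $a<\infty$ at $t=0$, and the least order of vanishing of an $n_j\times n_j$ minor of $L_j\omega(\cdot,u)$ is $a_j$. Then there is a filtration $F$ with
\[
Q(F)\leq a+n,\qquad Q_j(F)\geq a_j\quad(1\leq j\leq m).
\]
Moreover, $\sum_jc_ja_j\leq a$.
\end{prop}

\begin{proof}
We start with some linear algebra. Let $V$ be a finite-dimensional vector space, and let $B\subseteq V[[t]]$ be an $\R[[t]]$-submodule of real codimension $b<\infty$. Then $t^bV[[t]]\subseteq B$. Let $\lc_k(B)\leq V$ consist of the coefficients of $t^k$ in the \emph{polynomials of degree at most $k$} that belong to $B$. Multiplication by $t$ shows that these spaces increase with $k$, and they equal $V$ for $k\geq b$. The polynomials of degree at most $k$ in $B$ form a space of dimension $\sum_{i\leq k}\dim\lc_i(B)$. For $k\geq b$, this space has codimension $b$ among all polynomials of degree at most $k$. Hence
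\begin{equation}\label{E:count}
\sum_{k\geq0}\codim_V\lc_k(B)=b .
\end{equation}

Let $\mathcal J$ be the set of $\R^n$-valued polynomials $\bu(t)$ of degree at most $a$ with $\bu(0)\in O$. This is an open subset of a vector space. For $\bu\in\mathcal J$, define
\[
B_\bu:=\omega(t,\bu(t))\,\R[[t]]^n\subseteq\g[[t]] .
\]
By hypothesis, $t^{-a}\det\omega$ is analytic and nonzero along $\{0\}\times O$. The same is true of $t^{-a_j}$ times the vector of maximal minors of $L_j\omega$. By the Smith normal form, $B_\bu$ has codimension $a$ in $\g[[t]]$, and $L_jB_\bu$ has codimension $a_j$ in $(\g/\h_j)[[t]]$. Since $L_j\lc_k(B_\bu)\subseteq\lc_k(L_jB_\bu)$, \eqref{E:count} gives
\begin{equation}\label{E:count2}
\sum_{k\geq0}\codim\lc_k(B_\bu)=a,\qquad \sum_{k\geq0}\codim(\lc_k(B_\bu)+\h_j)\geq a_j .
\end{equation}

We claim that for a suitable $\bu_0$,
\begin{equation}\label{E:bracket}
[\lc_k(B_{\bu_0}),\lc_l(B_{\bu_0})]\subseteq\lc_{k+l}(B_{\bu_0}),\qquad k,l\geq1 .
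\end{equation}
For a tangent vector $\bv$ to $\mathcal J$ at $\bu$, let $\Theta_\bu(\bv)$ be the Taylor polynomial of degree $a$ of $\omega(t,\bu(t))\bv(t)$. Since $t^a\g[[t]]\subseteq B_\bu$, the image of $\Theta_\bu$ is exactly the set of polynomials of degree at most $a$ in $B_\bu$. Locally on $\mathcal J$, and for each small real $t$, the one-form $\bv\mapsto\omega(t,\bu(t))\bv(t)$ is the pullback of the Maurer--Cartan form under $\bu\mapsto\gamma(t,\bu(t))$. Taking Taylor coefficients in the Maurer--Cartan equation gives
\begin{equation}\label{E:MC}
\Theta([\mathcal V,\mathcal V'])\equiv \mathcal V\Theta(\mathcal V')-\mathcal V'\Theta(\mathcal V)+[\Theta(\mathcal V),\Theta(\mathcal V')]\pmod{t^{a+1}}
\end{equation}
for smooth vector fields $\mathcal V,\mathcal V'$ on $\mathcal J$.

For $0\leq k\leq a$, the space $\{\bv:\deg\Theta_\bu(\bv)\leq k\}$ is the kernel of a linear map depending smoothly on $\bu$. Choose $\bu_0$ near which all these maps have constant rank, so that the kernels form smooth bundles. In proving \eqref{E:bracket} we may assume $k+l\leq a$. Let $\xi\in\lc_k(B_{\bu_0})$ and $\xi'\in\lc_l(B_{\bu_0})$. There are vector fields $\mathcal V,\mathcal V'$ near $\bu_0$ such that $\Theta(\mathcal V)$ and $\Theta(\mathcal V')$ have degrees at most $k$ and $l$ everywhere, and their coefficients of $t^k$ and $t^l$ at $\bu_0$ are $\xi$ and $\xi'$.

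The first two terms on the right of \eqref{E:MC} have degree at most $\max(k,l)<k+l$. So at $\bu_0$ the left side is an element of $B_{\bu_0}$ of degree at most $k+l$, whose coefficient of $t^{k+l}$ is $[\xi,\xi']$. This proves \eqref{E:bracket}.

Set $F_0:=\{0\}$ and $F_k:=\lc_k(B_{\bu_0})$ for $k\geq1$. By \eqref{E:count2} and \eqref{E:bracket}, this is the required filtration. Condition \eqref{F} now gives $\sum c_ja_j\leq a+n$. Applying this to $\gamma(t^q,u)$ gives $q\sum c_ja_j\leq qa+n$, and we let $q\to\infty$.
\end{proof}

We next fix coordinates. Choose an analytic chart about the identity of $G$. Choose analytic charts on the $G/H_j$ so that $\pi_j$ consists of the first $n_j$ components of a volume-preserving analytic diffeomorphism $\chi_j$. If $n_j=n$, this is just a choice of chart on $G/H_j$. Otherwise, complete $\pi_j$ to a chart and replace the last coordinate by a primitive of the volume density. Let $U$ be a closed cube about the identity, of diameter at most one, so small that after translations $U$ and all $\chi_j(U)$ lie in $(0,1)^n$. We use Lebesgue measure in these coordinates.

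\emph{Definable} will mean definable in $\R_{\rm an}$, that is, globally subanalytic. A definable family is the collection of fibers of a definable set. The maps $\chi_j|_U$ are definable. We freely use closure under first-order constructions, definable choice, and the uniform bound on the number of connected components in a definable family; see \cite{vdDM}. We also use three further results.
\begin{itemize}
\item[(D1)] \emph{Parametrization} (Yomdin--Gromov, in the form of \cite[\S5]{PW}). Given a definable family of subsets of $[0,1]^n$ and $r\geq1$, each member of dimension at most $d$ is the union of the images of boundedly many maps $(0,1)^d\to\R^n$ of bounded $C^r$ norm. These maps may be taken from a definable family.
\item[(D2)] \emph{Puiseux's theorem with parameters} (\cite{Paw}, with analytic cell decomposition). If $O$ is an open cube and $f$ is bounded and definable on $(0,1)\times O$, then there are an integer $q\geq1$ and an open cube $O'\subseteq O$ such that $f(t^q,u)$ agrees, for small $t>0$, with a map analytic near $\{0\}\times O'$.
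\item[(D3)] \emph{Cell decomposition} \cite{CEGS}. There is $b=b(n)$ such that a Boolean combination of $N$ semialgebraic subsets of $\R^n$ of complexity at most $D$ is a disjoint union of $O_{n,D}(N^b)$ connected semialgebraic sets, of complexity bounded in terms of $n$ and $D$.
\end{itemize}
The boundary of a definable set has dimension less than $n$. So by (D1), uniformly over a definable family of subsets of $[0,1]^n$,
\begin{equation}\label{E:boundary}
|\{x:\dist(x,\partial S)\leq\sigma\}|\lesssim\sigma,\qquad 0<\sigma\lesssim1 .
\end{equation}

\begin{lemma}\label{L:charts}
Uniformly over a definable family of $C^1$ maps $\phi:(0,1)^n\to U$,
\[
\inf|\det d\phi|\lesssim\prod_j|\pi_j\phi((0,1)^n)|^{c_j},
\]
provided the $c_j$ are rational.
\end{lemma}

\begin{proof}
Let $J_j\phi$ be the sum of the absolute values of the maximal minors of $d(\pi_j\circ\phi)$. The sets
\[
E(\phi,s):=\Big\{u:\prod_jJ_j\phi(u)^{c_j}<s\,|\det d\phi(u)|\Big\}
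\]
form a definable family. We claim that for some $s>0$, $|E(\phi,s)|\leq\frac12$ for all $\phi$.

Suppose not. By \eqref{E:boundary}, for each $s$ some $E(\phi,s)$ contains a ball of fixed radius. By pigeonholing and monotonicity in $s$, there is one open cube $O$ such that for every $s\in(0,1)$ we have $O\subseteq E(\phi_s,s)$ for some $\phi_s$. We may choose $\phi_s$ definably in $s$. By (D2), after shrinking $O$, the map $\gamma(t,u):=\phi_{t^q}(u)$ extends analytically across $t=0$. Its Jacobian in $u$ is nonzero for small $t>0$. After shrinking $O$ again, the orders $a,a_j$ of Proposition~\ref{P:jets} are therefore finite and constant.

Now $\partial_u\gamma$ and $\partial_u(\pi_j\circ\gamma)$ are obtained from $\omega$ and $L_j\omega$ by multiplying on the left by invertible matrices that depend continuously on $\gamma$. The inclusion $O\subseteq E(\phi_{t^q},t^q)$ thus gives $\sum c_ja_j\geq a+q$. This contradicts Proposition~\ref{P:jets} and proves the claim.

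Freeze any $n-n_j$ coordinates of $u$. In each fiber of the resulting restriction of $\pi_j\circ\phi$, the points with nonzero Jacobian are isolated, so their number is uniformly bounded. The area formula and Fubini's theorem give
\[
\int J_j\phi\lesssim|\pi_j\phi((0,1)^n)| .
\]
Hence, outside a set of measure $\frac14$, we have $J_j\phi\lesssim|\pi_j\phi((0,1)^n)|$ for all $j$. It remains to evaluate at a point outside both this set and $E(\phi,s)$.
\end{proof}

\begin{prop}\label{P:definable}
For each $\eps>0$, uniformly over a definable family of sets $S\subseteq U$,
\[
|S|^{1+\eps}\lesssim\prod_j|\pi_jS|^{c_j}.
\]
\end{prop}

\begin{proof}
We may assume that the $c_j$ are rational. Indeed, $\cP$ is closed under decreasing the coordinates and $|\pi_jS|\leq1$. So it suffices to treat rational $c_j'\in[c_j/(1+\eps),c_j]$ and then to rename $\eps$.

Let $|S|>0$, take $r>n/\eps$, and parametrize $S$ by $C^{r+1}$ maps as in (D1). For one of these maps $\phi$, the function $J:=\det d\phi$ satisfies $|J(u_0)|\gtrsim|S|$ at some point $u_0$. On a cube in $(0,1)^n$ of side $\sigma|S|^{1/r}$ containing $u_0$, $J$ differs by $O(\sigma^r|S|)$ from its Taylor polynomial of degree $r-1$ at $u_0$. By Markov's inequality, this polynomial has modulus at least $\frac12|J(u_0)|$ on a subcube of comparable side. If $\sigma$ is a small constant, then $|J|\gtrsim|S|$ on that subcube.

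Composing $\phi$ with the affine parametrization of the subcube gives a map $(0,1)^n\to S$ whose Jacobian is $\gtrsim|S|^{1+n/r}$ everywhere. Such compositions lie in a definable family, so Lemma~\ref{L:charts} applies.
\end{proof}

\section{Sufficiency in general}\label{S:gen}

We write $\mathbf h$ for differential entropy, $\mathbf H$ for Shannon entropy, and $\mathbf I$ for mutual information. We will deduce the following from Proposition~\ref{P:definable}.

\begin{prop}\label{P:entropy}
For each $\eps>0$ there is $C$ such that every random variable $X$ with a positive continuous density on $U$ satisfies
\[
(1+\eps)\mathbf h(X)\leq\sum_jc_j\mathbf h(\pi_jX)+C .
\]
\end{prop}

\begin{proof}[Proof of Theorem~\ref{T:main}, assuming Proposition~\ref{P:entropy}]
We may assume that $K=U$ and that the $f_j$ are positive on $\pi_jU$. Put $q_j:=(1+\eps)p_j$ and $\cM:=\cM_U(f_1,\dots,f_m)$. Let $X$ have density $\cM^{-1}\prod_j f_j\circ\pi_j$ on $U$. Jensen's inequality gives
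\[
q_j\E\log f_j(\pi_jX)\leq\log\int_{\pi_jU}f_j^{q_j}-\mathbf h(\pi_jX).
\]
Therefore
\[
\log\cM=\mathbf h(X)+\sum_j\E\log f_j(\pi_jX)\leq C+\sum_j\log\|f_j\|_{L^{q_j}(\pi_jU)}.\qedhere
\]
\end{proof}

We first show that any definable set can be cut cheaply into pieces of fixed complexity with nearly equal fibers. Say that $S\subseteq U$ is \emph{$(j,\tau)$-uniform} if $|S|>0$ and every fiber $\{z:(y,z)\in\chi_jS\}$ has measure at most $e^\tau|S|/|\pi_jS|$.

\begin{lemma}\label{L:cut}
For each $\eta\in(0,\frac12]$ there is a definable family $\cC$ of subsets of $U$ with the following property. Let $\cT$ be any definable family of subsets of $U$. For $T\in\cT$, $1\leq j\leq m$, and $0<\tau\leq1$, there are countably many disjoint $(j,\tau)$-uniform sets $P\in\cC$, contained in $T$ and covering almost all of $T$, with
\[
\sum_P|P|^\eta\leq C_{\cT,\eta}\,\tau^{-n}.
\]
\end{lemma}

It is important that $\cC$ does not depend on $\cT$.

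\begin{proof}
Fix an integer $r>2nb/\eta$, with $b$ as in (D3), and parametrize $\partial T$ by $C^r$ maps on $(0,1)^{n-1}$. For $k\geq0$, divide their domains into cubes of side $2^{-k}$, and on each cube replace the map by a Taylor polynomial of degree $r-1$. Let $E_k$ be the union of the $C2^{-kr}$-neighborhoods of the resulting images. For suitable $C$, $E_k$ contains $\partial T$, and $|E_k|\lesssim2^{-kr}$ by \eqref{E:boundary}. The sets
\[
(U\cap E_0\cap\dots\cap E_{k-1})\setminus E_k,\qquad k\geq0,
\]
are disjoint and cover almost all of $U$.

By (D3), the $k$th set splits into $O(2^{knb})$ connected semialgebraic sets, whose complexity is bounded in terms of $n$ and $r$ alone. Each has measure $O(2^{-kr})$. Each misses $\partial T$, and so is contained in $T$ or disjoint from it. Those contained in $T$ form an almost everywhere partition of $T$ into sets $A$ with
\begin{equation}\label{E:cells}
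\sum_A|A|^{\eta/2}\lesssim\sum_k2^{k(nb-r\eta/2)}\lesssim1 .
\end{equation}

Now work in the coordinates $\chi_j$. For definable $A\subseteq[0,1]^{n_j+d}$ and $\mathbf k\in\mathbb Z_{\geq0}^d$, we define $A_{\mathbf k}$ by induction on $d$. If $d=0$, we take $A$ itself. Otherwise, let $A'$ be the set of $x'\in[0,1]^{n_j+d-1}$ for which
\[
e^{-(k_d+1)\tau/n}<|\{s:(x',s)\in A\}|\leq e^{-k_d\tau/n},
\]
and let $A_{\mathbf k}$ be the part of $A$ lying over $A'_{(k_1,\dots,k_{d-1})}$. The $A_{\mathbf k}$ partition almost all of $A$. Every nonempty fiber of $A_{\mathbf k}$ over $\R^{n_j}$ has measure between $e^{-(|\mathbf k|+d)\tau/n}$ and $e^{-|\mathbf k|\tau/n}$.

Taking $d=n-n_j$, the pieces of positive measure are $(j,\tau)$-uniform, and
\[
\sum_{\mathbf k}|A_{\mathbf k}|^\eta\leq|A|^{\eta/2}\sum_{\mathbf k}e^{-\eta|\mathbf k|\tau/2n}\lesssim\tau^{-n}|A|^{\eta/2}.
\]
With \eqref{E:cells}, this gives the required bound. The length of a one-dimensional fiber is a definable function, being a sum of boundedly many lengths of intervals. Treating the thresholds above as real parameters, we see that all the pieces lie in one definable family, which depends only on $r$ and the $\chi_j$.
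\end{proof}

Fix $X$ as in Proposition~\ref{P:entropy}, with density $\rho$, and put $Y_j:=\pi_jX$. A \emph{localization} is a countably valued random variable $W$, jointly distributed with $X$, together with definable sets $S_w\subseteq U$ of positive measure, such that $X\in S_W$ almost surely and $\mathbf h(X|W)>-\infty$. We write $\rho_w$ for the density of $X$ given $W=w$, and set
\begin{align*}
\Lambda(W)&:=-\mathbf h(X|W), & \ell(W)&:=-\E\log|S_W|,\\
\Lambda^j(W)&:=-\mathbf h(Y_j|W), & \ell^j(W)&:=-\E\log|\pi_jS_W| .
\end{align*}
Since $\chi_jU$ lies in the unit cube, $0\leq\ell^j\leq\ell\leq\Lambda$ and $\ell^j\leq\Lambda^j\leq\Lambda$. We say that $W'$ \emph{refines} $W$ if $W$ is a function of $W'$ and $S_{W'}\subseteq S_W$. In that case
\[
\Lambda(W')-\Lambda(W)=\mathbf I(X;W'|W),\qquad \Lambda^j(W')-\Lambda^j(W)=\mathbf I(Y_j;W'|W).
\]
For $0<\tau\leq1$, we will minimize the nonnegative quantity
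\[
R_\tau(W):=\Lambda(W)-(1-\tau)\ell(W)=(\Lambda(W)-\ell(W))+\tau\ell(W).
\]
The first term on the right measures how far $X$ is from being uniform on $S_W$. The second is a charge for using small sets.

\begin{lemma}\label{L:cost}
Let $\eta,\cC,\cT$ be as in Lemma~\ref{L:cut}. For all $j$ and $\tau$, a localization $V$ with sets in $\cT$ has a refinement $V'$ whose sets are $(j,\tau)$-uniform members of $\cC$, with
\[
R_\tau(V')\leq R_\tau(V)+\tau\big(2\eta\Lambda(V)+C\log(2/\tau)\big).
\]
\end{lemma}

\begin{proof}
Partition each $S_v$ by Lemma~\ref{L:cut}, and let $V'$ record $V$ and the piece $P$ containing $X$. Put $A:=C_{\cT,\eta}\tau^{-n}$. Suppose that $P$ has probability $p$ given $V=v$. The inequality $p\log(q/p)\leq q-p$, with $q=|P|^\eta/A$, reads
\[
(1-\eta)\,p\log\frac1p\leq\eta\,p\log\frac p{|P|}+p\log A+q-p .
\]
By Jensen's inequality, $\sum_Pp\log(p/|P|)\leq-\mathbf h(X|V=v)$. Summing over $P$ and averaging in $v$ gives
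\[
\mathbf H(V'|V)\leq2\eta\Lambda(V)+C\log(2/\tau).
\]
Finally, $\Lambda(V')=\Lambda(V)+\mathbf H(V'|V)$, while $\ell(V')\geq\ell(V)+\mathbf H(V'|V)$ because $\sum_P|P|/|S_v|=1$. Hence $R_\tau(V')\leq R_\tau(V)+\tau\mathbf H(V'|V)$.
\end{proof}

Say that a refinement $W'$ of $W$ is \emph{reduced} if there are weights $q_{w'}\geq0$ such that
\begin{equation}\label{E:reduced}
\PP(W'=w'\,|\,X=x,W=w)=\frac{q_{w'}\mathbf 1_{S_{w'}}(x)}{Z_w(x)},\qquad Z_w:=\sum_{w'}q_{w'}\mathbf 1_{S_{w'}},
\end{equation}
where $w'$ runs over the values lying above $w$. The next lemma is one step of Blahut's algorithm \cite{Blahut}.

\begin{lemma}\label{L:reduced}
Any refinement $W'$ of $W$ can be replaced by a reduced refinement $\widetilde W$ of $W$, using only sets of $W'$, with $R_\tau(\widetilde W)\leq R_\tau(W')$.
\end{lemma}

\begin{proof}
Let $p(w'|w)$ and $p(w'|x,w)$ be the conditional laws of $W'$. Define $\widetilde W$ by \eqref{E:reduced}, with $q_{w'}:=p(w'|w)|S_{w'}|^{\tau-1}$. By Jensen's inequality,
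\begin{equation}\label{E:blahut}
R_\tau(W')-\Lambda(W)=\E\log\frac{p(W'|X,W)}{q_{W'}}\geq-\E\log Z_W(X).
\end{equation}
Since $\int Z_w\leq1$, we have $\E[Z_W(X)/\rho_W(X)]\leq1$. Together with \eqref{E:blahut}, this shows that $\log Z_W(X)$ is integrable. Directly from the definition,
\[
\E\big[|S_{\widetilde W}|^{-\tau}Z_W(X)/\rho_W(X)\big]\leq1,
\]
so $\ell(\widetilde W)<\infty$. Mutual information is at most the average relative entropy of the kernel \eqref{E:reduced} with respect to any law depending only on $w$. Using $p(\cdot|w)$ for that law gives
\[
\mathbf I(X;\widetilde W|W)\leq(1-\tau)\ell(\widetilde W)-\E\log Z_W(X).
\]
Comparison with \eqref{E:blahut} completes the proof.
\end{proof}

We now construct a sequence of localizations. Fix $0<\eps\leq\frac18$, put $\tau_i:=(1-\eps)^i$, and take $\cC$ from Lemma~\ref{L:cut} with $\eta=\eps^2$. Let $\cT$ be the definable family consisting of $U$ and all sets
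\[
S,\qquad S\cap D,\qquad S\cap\pi_j^{-1}(\pi_jS'),
\]
where $S,S'\in\cC$ and $D$ is a cube.

Let $W_0$ be constant, with set $U$. For $i\geq1$, take $j\in\{1,\dots,m\}$ with $j\equiv i\pmod m$. Consider all refinements of $W_{i-1}$ whose sets are $(j,\tau_i)$-uniform members of $\cC$. These exist by Lemma~\ref{L:cost}. Choose one, $W_i$, for which $R_{\tau_i}$ is within $\tau_i$ of its infimum. By Lemma~\ref{L:reduced}, we may take it to be reduced.

Write $\Lambda_i,\ell_i,\Lambda_i^j,\ell_i^j$ for the quantities attached to $W_i$, and put $R_i:=R_{\tau_i}(W_i)$. By Lemma~\ref{L:cost}, every refinement $V$ of $W_{i-1}$ with sets in $\cT$ satisfies
\begin{equation}\label{E:min}
R_i\leq R_{\tau_i}(V)+2\eps^2\tau_i\Lambda(V)+Ci\tau_i .
\end{equation}
Here and below, constants are independent of $i$ and $X$. The next three lemmas use three different choices of $V$.

\begin{lemma}\label{L:volume}
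We have
\[
\sum_{i\geq0}\tau_i\Lambda_i\leq4\eps^{-1}\Lambda_0+C,\qquad \eps\sum_{i\geq0}\tau_i\ell_i\leq(1+8\eps)\Lambda_0+C .
\]
\end{lemma}

\begin{proof}
Take $V=W_{i-1}$ in \eqref{E:min}, noting that $R_{\tau_i}(W_{i-1})=R_{i-1}-\eps\tau_{i-1}\ell_{i-1}$ and $R_0=\Lambda_0$. With $\Sigma_I:=\sum_{i<I}\tau_i\Lambda_i$, summation gives
\[
R_I+\eps\sum_{i<I}\tau_i\ell_i\leq M_I:=\Lambda_0+2\eps^2\Sigma_I+C .
\]
For $i<I$ we have $\Lambda_i\leq R_i+\ell_i\leq M_I+\ell_i$. Hence
\[
\Sigma_I\leq2\eps^{-1}M_I\leq2\eps^{-1}\Lambda_0+\tfrac12\Sigma_I+C .
\]
Both assertions follow on letting $I\to\infty$.
\end{proof}

The next lemma says that $X$ is eventually close to uniform on $S_{W_I}$. This is where we need the refinements to be reduced.

\begin{lemma}\label{L:tail}
We have $\limsup_{I\to\infty}R_I\leq C$.
\end{lemma}

\begin{proof}
Let $D_k(x)$ be the dyadic subcube of $U$ of generation $k$ containing $x$. Choose $k_0$, depending on $X$, so that $\rho$ varies by at most a factor of $2$ on each cube of generation $k_0$. Fix $I$, and define the nonincreasing sequence
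\[
\beta_k:=\sum_{i=1}^I\PP\big(\dist(X,\partial S_{W_i})\leq2^{-k}\big).
\]
By \eqref{E:boundary}, $\int_U\dist(x,\partial S)^{-1/2}dx\lesssim1$ for $S\in\cC$ of positive measure. Jensen's inequality then gives $-\E\log\dist(X,\partial S_{W_i})\leq2\Lambda_i+C$. Thus
\begin{equation}\label{E:beta}
\sum_{k\geq1}\beta_k\leq A_I:=C\sum_{i=1}^I(1+\Lambda_i).
\end{equation}

Let $p(\cdot|x)$ be the law of $W_I$ given $X=x$. We compare $p(\cdot|x)$ and $p(\cdot|x^*)$ in total variation. For fixed $w$, the laws \eqref{E:reduced} at $x$ and $x^*$ are the normalized restrictions of one measure $q$ to two sets of labels, say $E$ and $E^*$. Their distance is the larger of $q(E\setminus E^*)/q(E)$ and $q(E^*\setminus E)/q(E^*)$. Coupling the two sequences $W_1,\dots,W_I$ step by step until they first differ, we get
\[
\TV\big(p(\cdot|x),p(\cdot|x^*)\big)\leq\sum_{i=1}^I\big[\PP(x^*\notin S_{W_i}|X=x)+\PP(x\notin S_{W_i}|X=x^*)\big].
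\]
Given $(X,W_I)$, draw $X^*$ from the law of $X$ conditioned on $D_k(X)$. The pair $(X,X^*)$ is symmetric and $|X-X^*|\leq2^{-k}$. So
\[
\E\TV\big(p(\cdot|X),p(\cdot|X^*)\big)\leq2\beta_k .
\]

Put $p_k(w|x):=\PP(W_I=w\,|\,X\in D_k(x))$, and call $k$ \emph{good} if $p(W_I|X)\leq2p_k(W_I|X)$. Where $p>2p_k$ we have $p\leq2(p-p_k)$. Hence, by convexity,
\[
\PP(k\text{ is not good})\leq2\,\E\TV\big(p(\cdot|X),p_k(\cdot|X)\big)\leq4\beta_k .
\]
Let $\lambda:=k_0+\lceil A_I\rceil$, and let $\kappa$ be the first good integer among $\lambda,2\lambda,4\lambda,\dots$. By \eqref{E:beta} and monotonicity,
\[
\PP(\kappa>2^s\lambda)\leq4\beta_{2^s\lambda}\leq2^{2-s},\qquad
\E\kappa\leq\lambda+4\sum_{s\geq0}2^s\lambda\beta_{2^s\lambda}\leq\lambda+8A_I .
\]
The first bound shows that $\mathbf H(\kappa)\lesssim1$.

Now take $V:=(W_I,\kappa,D_\kappa(X))$, with set $S_{W_I}\cap D_\kappa(X)$. By goodness and the choice of $k_0$, the density of $X$ given $V=(w,k,D)$ is at most
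\[
\frac4{|D|}\cdot\frac{\PP(W_I=w,\,X\in D)}{\PP(V=(w,k,D))}.
\]
For fixed $k$, the numerators $\PP(W_I=w,X\in D)$ sum to at most one. The log-sum inequality therefore gives
\[
\Lambda(V)\leq-\E\log|D_\kappa(X)|+\log4+\mathbf H(\kappa).
\]
Since $\ell(V)\geq-\E\log|D_\kappa(X)|$, we obtain $\Lambda(V)-\ell(V)\lesssim1$ and $\Lambda(V)\lesssim k_0+A_I$. By \eqref{E:min},
\[
R_I\leq C+C\tau_I(k_0+A_I+I).
\]
Finally, $\sum_i\tau_i(1+\Lambda_i)<\infty$ by Lemma~\ref{L:volume}, so $\tau_IA_I\to0$ by dominated convergence.
\end{proof}

\begin{lemma}\label{L:proj}
For each $j$,
\[
\Lambda_0^j\leq(1-\eps)^{-m}\Big(\eps\sum_{i\geq1}\tau_i\ell_i^j+8\eps\Lambda_0\Big)+C .
\]
\end{lemma}

\begin{proof}
Let $i\geq1$ with $i\equiv j\pmod m$. Given $(X,W_i)$, draw $W^*$ from the conditional law of $W_{i+m}$ given $(Y_j,W_i)$. Then $W^*$ determines $W_i$, and $(Y_j,W^*)$ has the same law as $(Y_j,W_{i+m})$. In particular $Y_j\in\pi_jS_{W^*}$ almost surely. Let $V$ be the variable $W^*$ equipped with the sets
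\[
S_{W_i}\cap\pi_j^{-1}(\pi_jS_{W^*})\in\cT .
\]
These contain $X$ and lie in $S_{W_i}$, so $V$ refines $W_i$. Since $W^*$ is independent of $X$ given $(Y_j,W_i)$,
\[
\Lambda(V)=\Lambda_i+\mathbf I(Y_j;W_{i+m}|W_i)=\Lambda_i+\Lambda_{i+m}^j-\Lambda_i^j\leq\Lambda_{i+m}.
\]
Since $S_{W_i}$ is $(j,\tau_i)$-uniform,
\[
\ell(V)\geq\ell_i+\ell_{i+m}^j-\ell_i^j-\tau_i .
\]
Insert these into \eqref{E:min}, and put $R_i^j:=\Lambda_i^j-(1-\tau_i)\ell_i^j$. The term $R_i$ cancels, leaving
\begin{equation}\label{E:step}
R_i^j\leq R_{i+m}^j+(\tau_i-\tau_{i+m})\ell_{i+m}^j+2\eps^2\tau_i\Lambda_{i+m}+Ci\tau_i .
\end{equation}

We sum \eqref{E:step} over $i=j,j+m,\dots$. At the start of the sum, since $\tau_{j-m}\geq1$,
\[
\Lambda_0^j\leq\Lambda_j^j\leq R_j^j+(\tau_{j-m}-\tau_j)\ell_j^j .
\]
For the other end, uniformity bounds the conditional entropy of $X$ along the fiber, given $(Y_j,W_i)$, by $\tau_i-\ell_i+\ell_i^j$. By the chain rule, $\Lambda_i^j-\ell_i^j\leq\Lambda_i-\ell_i+\tau_i$. Thus $R_i^j\leq R_i+\tau_i$ for $i\equiv j$, and Lemma~\ref{L:tail} applies. Using Lemma~\ref{L:volume} for the error terms, we obtain
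\[
\Lambda_0^j\leq\sum_{\substack{i\geq1\\ i\equiv j}}(\tau_{i-m}-\tau_i)\ell_i^j+8\eps(1-\eps)^{-m}\Lambda_0+C .
\]
To finish, note that
\[
\tau_{i-m}-\tau_i=(1-\eps)^{-m}\eps(\tau_i+\dots+\tau_{i+m-1}),
\]
and that $\ell_i^j$ is nondecreasing in $i$ because the sets are nested.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:entropy}]
Proposition~\ref{P:definable}, applied to $\cC$, gives $\sum_jc_j\ell_i^j\leq(1+\eps)\ell_i+C$ for all $i\geq1$. By Lemmas~\ref{L:proj} and~\ref{L:volume},
\[
\sum_jc_j\Lambda_0^j\leq(1-\eps)^{-m}\big[(1+\eps)(1+8\eps)+8m\eps\big]\Lambda_0+C .
\]
Here $\Lambda_0=-\mathbf h(X)\geq0$ and $\Lambda_0^j=-\mathbf h(\pi_jX)$. The coefficient of $\Lambda_0$ tends to $1$ as $\eps\to0$, which proves the proposition.
\end{proof}

\end{document}
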